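\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{thmtools,thm-restate}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cCFK}{\mathcal{CFK}}
\newcommand{\HFKm}{\mathit{HFK}^-}
\newcommand{\HFKh}{\widehat{\mathit{HFK}}}
\newcommand{\CFAm}{\mathit{CFA}^-}
\newcommand{\CFAh}{\widehat{\mathit{CFA}}}
\newcommand{\CFDh}{\widehat{\mathit{CFD}}}
\DeclareMathOperator{\Ord}{Ord}
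\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\title{Unknotting number and arbitrary satellite operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if $K$ is a non-trivial knot and $P$ is any pattern of winding number $\ell$, then $P(K)$ has unknotting number at least $|\ell|$. This was known for cables and, with the trefoil companion excluded, for L-space patterns. Hom, Lidman and Park conjectured the bound $|\ell|+1$. We prove their conjecture for all patterns when $K$ has knot Floer torsion order at least three, and for two further families of companions. The proof finds torsion in the knot Floer homology of $P(K)$ by deforming the bordered invariant of the complement of $K$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the unknotting number $u$ and the knot Floer torsion order $\Ord$ of satellite knots. A \emph{pattern} is a knot $P\subset S^1\times D^2$, and its \emph{winding number} $\ell$ is its class in $H_1(S^1\times D^2)\cong\bZ$. Identifying $S^1\times D^2$ with a framed neighborhood of a knot $K\subset S^3$, the \emph{companion}, carries $P$ to the \emph{satellite} $P(K)$. A change of framing has the same effect as twisting the pattern, which does not alter $\ell$. All of our results therefore hold for every framing, and we omit it from the notation.

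Scharlemann and Thompson \cite{ST} proved that a satellite knot with non-zero winding number has unknotting number at least two. Hom, Lidman and Park \cite{HLP} proved that $u(P(K))\ge|\ell|$ when $K$ is non-trivial and $P$ is an iterated cabling pattern, and they proposed the following.

\begin{conj}[{\cite[Conjecture 1.10]{HLP}}]\label{conj:HLP}
If $K$ is non-trivial and the pattern $P$ is neither the core of the solid torus nor contained in a ball, then $u(P(K))\ge|\ell|+1$.
\end{conj}

Chen, Zemke and Zhou \cite{CZZ} recently treated \emph{L-space patterns}, those for which the union of $P$ with a meridian of the solid torus is an L-space link. Their main theorem \cite[Theorem 1.1]{CZZ} gives $u(P(K))\ge |\ell|$ when $P$ is a composition of braided L-space patterns and $K$ is neither the unknot nor $T_{2,3}$. Both papers use the inequality $u\ge\Ord$ of Alishahi and Eftekhary \cite{AE}. Both then compute part of the knot Floer complex of the satellite from a formula that is special to the patterns considered.

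Our first result removes every hypothesis on the patterns, along with the exception for the trefoil.

\begin{restatable}{thm}{Iterate}\label{thm:iterate}
Let $K$ be a non-trivial knot, and let $P_1,\dots,P_k$ be arbitrary patterns with winding numbers $\ell_1,\dots,\ell_k$. Then
\[
u(P_k\circ\cdots\circ P_1(K))\ge|\ell_k\cdots\ell_1|.
\]
\end{restatable}

So no satellite can miss the bound in Conjecture~\ref{conj:HLP} by more than one. For many companions we obtain the conjecture itself.

\begin{restatable}{thm}{ConjCases}\label{thm:conj}
Let $P$ be any pattern with winding number $\ell\ne0$. Then $u(P(K))\ge2|\ell|\ge|\ell|+1$ in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Ord(K)\ge3$;
\item up to mirroring, $K$ is concordant to a non-trivial L-space knot whose Alexander polynomial is not that of any $T_{2,2g+1}$; for example, $K=T_{p,q}$ with $3\le p<q$;
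\item $K=P'(K')$, where $K'$ is non-trivial and $P'$ has winding number at least two in absolute value.
\end{enumerate}
\end{restatable}

Case (a) was proved in \cite{HLP} with $3$ replaced by a constant depending on $P$, and with the conclusion $u(P(K))\ge|\ell|+1$.

These theorems come from bounds on the torsion in knot Floer homology. Write
\begin{equation}\label{eq:HFK}
\HFKm(K)\cong\bF[U]\oplus\bigoplus_{i=1}^{r(K)}\bF[U]/U^{\Ord_i(K)},\qquad \Ord_1(K)\ge\cdots\ge\Ord_{r(K)}(K)\ge1,
\end{equation}
where $\bF=\bZ/2$, and put $\Ord_i(K)=0$ for $i>r(K)$. The torsion order is $\Ord(K)=\Ord_1(K)$. We show that each torsion summand for the companion forces a long one for the satellite.

\begin{restatable}{thm}{TorOrd}\label{thm:torsion}
For every pattern $P$ of winding number $\ell$, every knot $K$, and $1\le i\le r(K)$,
\[
\Ord_i(P(K))\ge|\ell|\cdot\max\{\Ord_i(K)-1,\,1\}.
\]
In particular, $\Ord(P(K))\ge|\ell|\cdot\max\{\Ord(K)-1,1\}$ if $K$ is non-trivial.
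\end{restatable}

For L-space companions the bound can be raised.

\begin{restatable}{thm}{TorOrdL}\label{thm:Lspace}
Suppose that $K$ is concordant to an L-space knot $J$ or to its mirror. For every pattern $P$ of winding number $\ell$ and every $i\ge1$,
\[
\Ord_i(P(K))\ge|\ell|\cdot\Ord_i(J).
\]
\end{restatable}

Since $\dim\HFKh(K)=2r(K)+1$, Theorem~\ref{thm:torsion} refines the inequality $\dim\HFKh(P(K))\ge\dim\HFKh(K)$ for $\ell\neq0$. That inequality is due to Baldwin, Hanselman and Sivek \cite[Corollary 1.5]{BHS}, and earlier to Shen \cite{Shen} for $(1,1)$-patterns. Theorem~\ref{thm:torsion} also has the following consequences, which for cables are due to Dey \cite{Dey} (non-thinness) and to Hom, Lidman and Park \cite{HLP} (slice disks).

\begin{restatable}{cor}{Apps}\label{cor:apps}
Let $K$ be non-trivial and let $P$ have winding number $\ell$.
\begin{enumerate}[label=\textup{(\alph*)}]
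\item The group $\HFKh(P(K))$ is non-zero in two $\delta$-gradings that differ by at least $|\ell|-1$. Hence $P(K)$ is neither Floer thin nor quasi-alternating if $|\ell|\ge2$.
\item Every smooth slice disk for $P(K)$ in $B^4$ has at least $|\ell|+1$ local minima.
\end{enumerate}
\end{restatable}

The idea of the proof is the following. In the bordered Floer theory of Lipshitz, Ozsv\'ath and Thurston \cite{LOT}, a complex for $\HFKm(P(K))$ is obtained by pairing a module for the pattern with a module for the companion. The first can be very complicated, but after $U$ is inverted it depends only on $\ell$. We perturb the second by terms divisible by $U^k$, in such a way that the homology with $U$ inverted becomes larger. A perturbation of this size cannot lower the rank of a differential unless the original homology has torsion of order at least $k$.

\begin{rem}\label{rem:limits}
We do not prove Conjecture~\ref{conj:HLP} in full. By the results above and \cite{ST}, a counterexample would have $|\ell|\ge2$, $\Ord(K)\le2$, and $u(P(K))=\Ord(P(K))=|\ell|$. The torsion order alone cannot exclude this: for every $\ell\ge1$ there is a satellite with $\Ord(P(K))=\ell$, as we recall in Remark~\ref{rem:sharp}.

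For special patterns, better additive constants are known, and we do not recover them. The bound $\Ord(P(K))\ge|\ell|(\Ord(K)-1)+1$ holds for cables \cite[Proposition 1.3]{HLP} and for braided L-space patterns \cite[Theorem 1.5]{CZZ}. For L-space patterns and $K\ne T_{2,3}$, \cite[Theorem 1.4]{CZZ} adds a term $\theta(P)\ge0$ to the bound on $\Ord(P(K))$ in Theorem~\ref{thm:torsion}.
\end{rem}

\begin{rem}
Eftekhary \cite[Theorem 1.2]{Eft} showed that $\Ord$ is also a lower bound for the proper rational unknotting number. As in \cite{CZZ}, Theorems~\ref{thm:iterate} and~\ref{thm:conj} therefore hold for that invariant as well.
\end{rem}

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation for knot Floer homology and proves the algebraic lemma that detects torsion. Section~\ref{sec:bordered} states the results we need from bordered Floer homology. In Section~\ref{sec:deform} we analyze the module of a pattern with $U$ inverted and construct deformations of the module of the companion. Theorems~\ref{thm:torsion} and~\ref{thm:Lspace} are proved in Section~\ref{sec:main}, and the topological applications in Section~\ref{sec:apps}.

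\section{Preliminaries on Heegaard Floer homology}\label{sec:prelim}

\subsection{Knot Floer homology}
The knot Floer complex $\cCFK(K)$ \cite{OSknots,Ras} is a finitely generated free complex over $\bF[W,Z]$ with a bigrading $(\gr_w,\gr_z)$. The variables $W$ and $Z$ have bidegrees $(-2,0)$ and $(0,-2)$, and $\partial$ has bidegree $(-1,-1)$. The Alexander grading $A=\frac12(\gr_w-\gr_z)$ is preserved by $\partial$, and $A(W)=-1$, $A(Z)=1$. We always take a \emph{reduced} model $C$ of $\cCFK(K)$, so that $\partial\equiv0$ modulo $(W,Z)$. Then $C/(W,Z)=\HFKh(K)$.

The module $\HFKm(K)$ is $H_*(C/Z)$, with $U$ acting as $W$. We use the following standard facts.
\begin{itemize}
\item The module $H_*(C/W)$ over $\bF[Z]$ also has the form \eqref{eq:HFK}, with the same exponents. These exponents are unchanged if $K$ is reversed or mirrored.
\item $H_*(C[Z^{-1}])\cong\bF[W,Z^{\pm1}]$, since inverting $Z$ forgets the basepoint $z$.
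\item If $K$ is non-trivial then $r(K)\ge1$, because $\HFKh$ detects the genus \cite{OSgenus}.
\end{itemize}

\subsection{Simplified bases and staircases}\label{subsec:bases}
Write $r=r(K)$ and $n_i=\Ord_i(K)$. By the structure theory of graded complexes over a polynomial ring in one variable, $C$ has a homogeneous basis $\eta_0,\eta_1,\eta_1',\dots,\eta_r,\eta_r'$ with
\begin{equation}\label{eq:eta}
\partial\eta_i\equiv W^{n_i}\eta_i',\qquad \partial\eta_i'\equiv\partial\eta_0\equiv0\pmod Z\qquad(1\le i\le r).
\end{equation}
Let $V$ be the $\bF$-span of this basis, so that $C=V[W,Z]$ and $V\cong\HFKh(K)$. Let $\partial_0$ be the differential of $C/W=V[Z]$. This complex has a homogeneous $\bF[Z]$-basis $\xi_0,\xi_1,\xi_1',\dots,\xi_r,\xi_r'$ with
\begin{equation}\label{eq:xi}
\partial_0\xi_i=Z^{n_i}\xi_i',\qquad\partial_0\xi_i'=\partial_0\xi_0=0\qquad(1\le i\le r).
\end{equation}
Reducing modulo $Z$ gives a second basis of $V$, which we denote by the same letters. The two bases are called \emph{horizontally} and \emph{vertically simplified}.

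A \emph{staircase} is a complex with basis $x_0,y_1,x_1,\dots,y_e,x_e$ and differential
\begin{equation}\label{eq:staircase}
\partial y_j=W^{a_j}x_{j-1}+Z^{b_j}x_j,\qquad\partial x_j=0,
\end{equation}
where $a_j,b_j\ge1$. If $J$ is an L-space knot, meaning that it has a positive L-space surgery, then $\cCFK(J)$ is a staircase. The sequence $a_1,b_1,\dots,a_e,b_e$ is palindromic and lists the gaps between consecutive exponents of the Alexander polynomial of $J$ \cite{OSlens}. The numbers $\Ord_i(J)$ are the $a_j$ in decreasing order. If $K$ is concordant to $J$, then modulo $WZ$ this staircase is the standard complex of $K$, and it is a direct summand of $C/(WZ)$ \cite[Theorem 1.3 and Corollary 6.2]{DHST}.

\subsection{The knot Floer torsion order}
The link with the unknotting number is the inequality
\begin{equation}\label{eq:AE}
u(K)\ge\Ord(K)
\end{equation}
of \cite[Theorem 1.1]{AE}. We will detect torsion with the following elementary lemma, a form of the stability of the Smith normal form.

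\begin{lem}\label{lem:rank}
Let $X$ be a finitely generated free $\bF[U]$-module with two differentials $d$ and $d'$ that agree modulo $U^k$, where $k\ge1$. Suppose that
\[
H_*(X,d)\cong\bF[U]\oplus\bigoplus_j\bF[U]/U^{e_j}\qquad\text{and}\qquad\dim_{\bF(U)}H_*(X\otimes\bF(U),d')=1+2s.
\]
Then at least $s$ of the exponents $e_j$ satisfy $e_j\ge k$.
\end{lem}

\begin{proof}
Let $b$ be the rank of $d$. Then $X$ has rank $2b+1$, and $d'$ has rank $b-s$. Since $\im d$ is free, the sequence $0\to H_*(X,d)\to\coker d\to\im d\to0$ splits. Hence
\[
\coker d\cong\bF[U]^{b+1}\oplus\bigoplus_j\bF[U]/U^{e_j},
\]
and $(\coker d)/U^k$ has exactly $b+1+\#\{j:e_j\ge k\}$ summands isomorphic to $\bF[U]/U^k$. On the other hand, this module equals $(\coker d')/U^k$. As $\coker d'$ has rank $b+1+s$, there are at least $b+1+s$ such summands.
\end{proof}

\section{Background on bordered Floer homology}\label{sec:bordered}

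\subsection{Type-$D$ and type-$A$ modules}
We follow \cite[Chapters 2 and 11]{LOT}. The torus algebra $\cA$ is spanned over $\bF$ by two idempotents $\iota_0,\iota_1$ and six elements $\rho_1,\rho_2,\rho_3,\rho_{12},\rho_{23},\rho_{123}$. The non-zero products among these six are
\[
\rho_1\rho_2=\rho_{12},\qquad\rho_2\rho_3=\rho_{23},\qquad\rho_1\rho_{23}=\rho_{12}\rho_3=\rho_{123}.
\]
Put $\rho_\emptyset=1$. We will use coefficients in $\bF$, $\bF[U]$ or $\bF(U)$, and extend scalars without comment.

A \emph{type-$D$ module} is a finitely generated free module $N=N^0\oplus N^1$ over the coefficient ring, with linear \emph{coefficient maps}
\[
D_1,D_3,D_{123}\colon N^0\to N^1,\qquad D_2\colon N^1\to N^0,\qquad D_{12}\colon N^0\to N^0,\qquad D_{23}\colon N^1\to N^1,
\]
and $D_\emptyset\colon N^j\to N^j$, such that $\sum_{I,J}\rho_I\rho_J\otimes D_JD_I=0$. If $D_{12}=D_{123}=0$, this relation follows from
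\begin{equation}\label{eq:typeD}
D_\emptyset^2=D_2D_1=D_3D_2=D_{23}D_1=0,\qquad D_\emptyset D_I=D_ID_\emptyset\quad(I=1,2,3,23).
\end{equation}
We call $N$ \emph{bounded} if every sufficiently long composite of coefficient maps is zero.

A \emph{type-$A$ module} is a strictly unital right $A_\infty$-module $M$ over $\cA$, with operations $m_{j+1}$ that are linear over the coefficient ring. For bounded $N$, the box tensor product $M\boxtimes N$ is the complex $(M\iota_0\otimes N^0)\oplus(M\iota_1\otimes N^1)$ with differential
\begin{equation}\label{eq:box}
\partial(x\otimes y)=\sum_{j\ge0}\ \sum_{I_1,\dots,I_j}m_{j+1}(x,\rho_{I_1},\dots,\rho_{I_j})\otimes D_{I_j}\cdots D_{I_1}(y).
\end{equation}
Tensor products are taken over the coefficient ring. The homotopy type of $M\boxtimes N$ depends only on the homotopy types of $M$ and of the bounded module $N$ \cite[Section 2.4]{LOT}.

\subsection{The module of a knot complement}
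Let $X_f(K)$ be the complement of $K$, bordered by the meridian and the $f$-framed longitude. An arrow $x\xrightarrow{I}y$ below means that $D_I(x)=y$.

\begin{thm}[{\cite[Theorems 11.26 and A.11]{LOT}}]\label{thm:CFD}
Let $h\ge1$ and $f=2\tau(K)-h$. Then $\CFDh(X_f(K))$ is homotopy equivalent to the following type-$D$ module over $\bF$. We have $N^0=V$, and $N^1$ has a basis consisting of $\gamma_1,\dots,\gamma_h$ and of $\kappa_{i,j},\lambda_{i,j}$ for $1\le i\le r$ and $1\le j\le n_i$. The non-zero values of the coefficient maps are
\begin{gather*}
\xi_i\xrightarrow{1}\kappa_{i,1}\xleftarrow{23}\cdots\xleftarrow{23}\kappa_{i,n_i}\xleftarrow{123}\xi_i',\qquad
\eta_i\xrightarrow{3}\lambda_{i,1}\xrightarrow{23}\cdots\xrightarrow{23}\lambda_{i,n_i}\xrightarrow{2}\eta_i',\\
\xi_0\xrightarrow{1}\gamma_1\xleftarrow{23}\cdots\xleftarrow{23}\gamma_h\xleftarrow{3}\eta_0.
\end{gather*}
Here $D_1$ and $D_{123}$ are specified on the vertically simplified basis of $V$, and $D_3$ on the horizontally simplified basis.
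\end{thm}

\subsection{The module of a pattern}\label{subsec:pattern}
Let $Y$ be the bordered solid torus for which $Y\cup X_f(K)$ is the meridional filling $S^3$. It has a genus one Heegaard diagram with a single generator $x=x\iota_0$. The resulting module $\cS\simeq\CFAh(Y)$ has the operations
\begin{equation}\label{eq:S}
m_{j+3}(x,\rho_3,\underbrace{\rho_{23},\dots,\rho_{23}}_{j},\rho_2)=x\qquad(j\ge0),
\end{equation}
and no others apart from the action of the idempotents \cite[Chapter 11]{LOT}.

The satellite $P(K)$ is a knot in $Y$, with the same winding number as $P$. Once it is oriented, it can be represented by a doubly pointed bordered Heegaard diagram $(\cH,z,w)$ for $Y$, with $z$ on the boundary \cite[Section 11.4]{LOT}. Any such diagram is provincially admissible, because $H_2(Y)=0$. The type-$A$ module $M=\CFAm(\cH,z,w)$ is free over $\bF[U]$ on the generators of $\cH$. Its operations count holomorphic curves whose domains $B$ avoid $z$, each with weight $U^{n_w(B)}$. Setting $U=1$ gives $\CFAh(\cH,z)$, which is homotopy equivalent to $\cS$ by the invariance of $\CFAh(Y)$.

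\begin{thm}[{\cite[Theorem 11.19]{LOT}}]\label{thm:pairing}
If $N$ is a bounded model for $\CFDh(X_f(K))$, then $H_*(M\boxtimes N)\cong\HFKm(P(K))$ as $\bF[U]$-modules.
\end{thm}

\section{Deformations of the satellite complex}\label{sec:deform}

Theorems~\ref{thm:torsion} and~\ref{thm:Lspace} are trivial for $\ell=0$ and involve only $|\ell|$. In this section and the next we assume that the winding number is non-zero, write $\ell\ge1$ for its absolute value, and put
\[
t=U^\ell.
\]

\subsection{The module of a pattern with $U$ inverted}
The next proposition is all that we need to know about the pattern. Its proof is the change of basis familiar from Floer homology with twisted coefficients.

\begin{prop}\label{prop:generic}
For a suitable orientation of $P$, the following holds. If $N$ is any bounded type-$D$ module over $\bF[U]$, then $(M\boxtimes N)\otimes\bF(U)$ is homotopy equivalent to $N^0\otimes\bF(U)$ with the differential
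\begin{equation}\label{eq:generic}
D_\emptyset+\sum_{j\ge0}t^{j+1}D_2D_{23}^jD_3.
\end{equation}
\end{prop}

\begin{proof}
We use two facts from \cite[Chapter 4]{LOT} about domains that avoid $z$. Any two generators $x,y$ of $\cH$ are joined by a domain $B\in\pi_2(x,y)$, since $Y$ has a unique $\mathrm{Spin}^c$ structure. The periodic domains form a group isomorphic to $H_2(Y,\partial Y)\cong\bZ$.

The multiplicities of a periodic domain along $\partial\cH$ are determined by its class in $H_2(Y,\partial Y)$. The genus one diagram shows that one of the two generators, say $\Pi$, has multiplicities $0,1,1$ along $\rho_1,\rho_2,\rho_3$. The number $n_w(\Pi)=n_w(\Pi)-n_z(\Pi)$ is the algebraic intersection number of the oriented knot with the corresponding meridian disk of $Y$. It is therefore $\pm\ell$, and it changes sign if the knot is reversed. We choose the orientation, and a diagram representing it, so that $n_w(\Pi)=\ell$.

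Let $e(B)$ be the multiplicity of a domain $B$ along $\rho_3$. The additive function $n_w-\ell e$ vanishes on $\Pi$, hence on all periodic domains. So there is an integer-valued function $c$ on the generators such that
\[
n_w(B)=\ell\, e(B)+c(y)-c(x)\qquad\text{for all }B\in\pi_2(x,y).
\]
If $B$ contributes to $m_{j+1}(x,\rho_{I_1},\dots,\rho_{I_j})$, then $e(B)$ is the number of $I_1,\dots,I_j$ that lie in $\{3,23,123\}$. Now give $M\otimes\bF(U)$ the basis $\{U^{c(x)}x\}$. In this basis, its operations are those of $\CFAh(\cH,z)$, multiplied by one factor of $t$ for each input $\rho_3$, $\rho_{23}$ or $\rho_{123}$.

Let $N_t$ be obtained from $N\otimes\bF(U)$ by multiplying $D_3$, $D_{23}$ and $D_{123}$ by $t$. It is a bounded type-$D$ module, because rescaling $\rho_3,\rho_{23},\rho_{123}$ by $t$ is an automorphism of $\cA\otimes\bF(U)$. By \eqref{eq:box},
\[
(M\boxtimes N)\otimes\bF(U)\cong\CFAh(\cH,z)\boxtimes N_t\simeq\cS\boxtimes N_t.
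\]
By \eqref{eq:S}, the last complex is the one in the statement.
\end{proof}

We fix this orientation from now on. It has no effect on the numbers $\Ord_i(P(K))$.

\subsection{Deformations of the module of the companion}
We replace the chains $\kappa$ and $\gamma$ of Theorem~\ref{thm:CFD} by a truncated copy of the complex $C/W$ itself, in the spirit of the basis-free model in \cite[Chapter 11]{LOT}. In this form the module is easy to deform.

Fix bases as in Section~\ref{subsec:bases}. Choose an integer $h\ge1$ such that $A(\xi_0)-h<A(v)$ for every non-zero homogeneous $v\in V$, and use the framing $f=2\tau(K)-h$ in Section~\ref{subsec:pattern}. Let
\[
L\subset V[Z^{\pm1}]\big/V[Z]
\]
be the span of the homogeneous elements of Alexander grading at least $A(\xi_0)-h$. This space is finite-dimensional, and $Z$ acts on it nilpotently. It contains $\xi_0Z^{-h}$, and it contains $vZ^{-1}$ for all $v\in V$. We give $U$ Alexander grading zero. Any $\bF[U,Z]$-linear endomorphism of $V[U,Z]$ that does not lower the Alexander grading then induces an endomorphism of $L[U]$.

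\begin{define}\label{def:deformation}
A \emph{deformation of order $k\ge1$} consists of the following data.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} An $\bF[U,Z]$-linear map $d\colon V[U,Z]\to V[U,Z]$ that does not lower the Alexander grading, with $d^2=0$ and $d\equiv\partial_0\pmod{U^k}$. We require that there be $p_1,\dots,p_r\in\bF[U]$ with
\[
d\eta_i\equiv p_i\eta_i',\qquad d\eta_i'\equiv d\eta_0\equiv0\pmod Z.
\]
\item\label{D2} An element $\zeta\in L[U]$ with $d\zeta=0$ and $\zeta\equiv\xi_0Z^{-h}\pmod{U^k}$.
\item\label{D3} Elements $q_1,\dots,q_r\in U^k\bF[U]$.
\end{enumerate}
The deformation \emph{kills} the index $i$ if $t^{n_i}+q_it+p_i=0$. The \emph{trivial deformation} has $d=\partial_0$, $\zeta=\xi_0Z^{-h}$ and all $q_i=0$. It has $p_i=0$, since $C$ is reduced.
\end{define}

To a deformation we associate the $\bF[U]$-modules
\[
N^0=V[U],\qquad N^1=\Lambda[U]\oplus L[U],
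\]
where $\Lambda$ has basis $\{\lambda_{i,j}:1\le i\le r,\ 1\le j\le n_i\}$. We set $D_{12}=D_{123}=0$ and define the other coefficient maps as follows:
\begin{itemize}
\item $D_\emptyset$ is $d$ modulo $Z$ on $V[U]$, is $d$ on $L[U]$, and is zero on $\Lambda[U]$;
\item $D_1(v)=vZ^{-1}$ for $v\in V$;
\item $D_3(\eta_i)=\lambda_{i,1}+q_i\lambda_{i,n_i}$ and $D_3(\eta_i')=0$ for $1\le i\le r$, and $D_3(\eta_0)=\zeta$;
\item $D_{23}$ is multiplication by $Z$ on $L[U]$, while $D_{23}(\lambda_{i,j})=\lambda_{i,j+1}$ for $j<n_i$ and $D_{23}(\lambda_{i,n_i})=0$;
\item $D_2(\lambda_{i,n_i})=\eta_i'$, and $D_2$ vanishes on the other $\lambda_{i,j}$ and on $L[U]$.
\end{itemize}

\begin{lem}\label{lem:typeD}
These maps make $N$ a bounded type-$D$ module over $\bF[U]$.
\end{lem}

\begin{proof}
We check \eqref{eq:typeD}. We have $D_\emptyset^2=0$ because $d^2=0$. The image of $D_1$ lies in $L[U]$ and is annihilated by $Z$, so $D_2D_1=D_{23}D_1=0$. The images of $D_2$ and of $D_\emptyset|_{N^0}$ lie in the span of the $\eta_i'$, on which $D_3$ and $D_\emptyset$ vanish. This gives
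\[
D_3D_2=D_\emptyset D_2=D_3D_\emptyset=0.
\]
Also $D_2D_\emptyset=0$, since $D_\emptyset(N^1)\subset L[U]$, and $D_\emptyset D_3=0$, since $d\zeta=0$. Finally, $D_\emptyset$ commutes with $D_1$ and $D_{23}$ because $d$ is linear over $\bF[Z]$.

For boundedness, decompose $N$ into four summands, in this order: the span of $\eta_0,\eta_1,\dots,\eta_r$; the module $\Lambda[U]$; the span of $\eta_1',\dots,\eta_r'$; and the module $L[U]$. Every coefficient map sends each summand into the sum of the later ones, with two exceptions. The first is $D_{23}$ on $\Lambda[U]$, which is nilpotent. The second is the pair $d$, $Z$ on $L[U]$, which commute and are nilpotent.
\end{proof}

Let $N_{\mathrm{triv}}$ be the module of the trivial deformation. It is defined over $\bF$.

\begin{lem}\label{lem:model}
$N_{\mathrm{triv}}$ is homotopy equivalent to $\CFDh(X_f(K))$.
\end{lem}

\begin{proof}
Let $\xi$ range over the basis \eqref{eq:xi}. The elements $\xi Z^{-j}$ with $j\ge1$ and $A(\xi)-j\ge A(\xi_0)-h$ form a basis of $L$, and $D_1(\xi)=\xi Z^{-1}$. The only $D_\emptyset$ arrows are
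\[
\xi_iZ^{-n_i-j}\longrightarrow\xi_i'Z^{-j}\qquad(j\ge1).
\]
The two ends of such an arrow have the same Alexander grading, so one lies in $L$ exactly when the other does. We remove all of these arrows by the usual cancellation \cite[Section 2.6]{Lev}. The generators of $L$ that remain are
\[
\kappa_{i,j}=\xi_iZ^{-j}\quad(1\le j\le n_i)\qquad\text{and}\qquad\gamma_j=\xi_0Z^{-j}\quad(1\le j\le h).
\]

Canceling an arrow $x\to y$ replaces each zigzag $a\xrightarrow{I}y\leftarrow x\xrightarrow{J}b$ by an arrow from $a$ to $b$ labeled $\rho_I\rho_J$. Here $J=23$. Moreover $I=23$, except for the arrow $\xi_i'\xrightarrow{1}\xi_i'Z^{-1}$. Since $\rho_{23}\rho_{23}=0$ and $\rho_1\rho_{23}=\rho_{123}$, the only new arrows are $\xi_i'\xrightarrow{123}\kappa_{i,n_i}$. The result is the module of Theorem~\ref{thm:CFD}.
\end{proof}

\subsection{From deformations to torsion}

\begin{prop}\label{prop:criterion}
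If some deformation of order $k$ kills at least $s\ge1$ indices, then $\Ord_s(P(K))\ge k$.
\end{prop}

\begin{proof}
Let $N$ be the module of the deformation. The modules $N$ and $N_{\mathrm{triv}}$ have the same underlying $\bF[U]$-module, and their coefficient maps agree modulo $U^k$. By \eqref{eq:box}, $M\boxtimes N_{\mathrm{triv}}$ and $M\boxtimes N$ are therefore given by two differentials on one finitely generated free $\bF[U]$-module, and these differentials agree modulo $U^k$.

By Lemma~\ref{lem:model} and Theorem~\ref{thm:pairing}, the first complex has homology $\HFKm(P(K))$. To compute the homology of the second over $\bF(U)$ we apply Proposition~\ref{prop:generic}. The differential \eqref{eq:generic} vanishes on each $\eta_i'$. It vanishes on $\eta_0$, because $D_{23}$ preserves $L[U]$ and $D_2$ is zero there. For $1\le i\le r$ it sends
\[
\eta_i\longmapsto(p_i+t^{n_i}+q_it)\,\eta_i'.
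\]
So the homology has dimension $1+2s'$, where $s'\ge s$ is the number of indices killed. The claim follows from Lemma~\ref{lem:rank}.
\end{proof}

\section{Proof of the main bound}\label{sec:main}

It remains to write down deformations.

\subsection{Arbitrary companions}
The first deformation shortens the chains $\lambda$. It uses only the complex $C/Z$.

\begin{prop}\label{prop:long}
If $1\le i\le r$ and $n_i\ge2$, then $\Ord_i(P(K))\ge\ell(n_i-1)$.
\end{prop}

\begin{proof}
Take $d=\partial_0$ and $\zeta=\xi_0Z^{-h}$, so that all $p_j$ are zero. Put $q_j=t^{n_j-1}$ for $j\le i$ and $q_j=0$ for $j>i$. Since $n_j\ge n_i$ for $j\le i$, this is a deformation of order $\ell(n_i-1)$. It kills $1,\dots,i$, so Proposition~\ref{prop:criterion} applies.
\end{proof}

This says nothing about arrows of length one. To reach them we use the relation $\partial^2=0$ over the full ring $\bF[W,Z]$. That relation also plays an essential role for cables; see \cite[Proposition 2.8]{HLP}.

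\begin{prop}\label{prop:all}
If $1\le i\le r$, then $\Ord_i(P(K))\ge\ell$.
\end{prop}

\begin{proof}
Let $d$ be obtained from the differential of $C=V[W,Z]$ by substituting $t$ for $W$. Then $d^2=0$ and $d\equiv\partial_0\pmod{U^\ell}$. If $W^aZ^bv'$ is a term of $\partial v$, then $A(Z^bv')=A(v)+a$, so $d$ does not lower the Alexander grading. By \eqref{eq:eta}, condition \ref{D1} holds with $k=\ell$ and $p_j=t^{n_j}$.

Next we construct $\zeta$. Multiplication by $W$ is injective on $H_*(C[Z^{-1}])\cong\bF[W,Z^{\pm1}]$. The long exact sequence of
\[
0\to C[Z^{-1}]\xrightarrow{\ W\ }C[Z^{-1}]\to(C/W)[Z^{-1}]\to0
\]
therefore shows that reduction modulo $W$ is surjective on homology. Every boundary lifts to a boundary, so every cycle lifts to a cycle. Choose a cycle $\widetilde\xi\in C[Z^{-1}]$ that lifts $\xi_0$. After discarding its other homogeneous components, we may assume that it has Alexander grading $A(\xi_0)$.

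Substitute $t$ for $W$ in $\widetilde\xi Z^{-h}$, and let $\zeta$ be the image of the result in $(V[Z^{\pm1}]/V[Z])[U]$. The substitution does not lower the Alexander grading of any term, so $\zeta\in L[U]$. Furthermore $d\zeta=0$ and $\zeta\equiv\xi_0Z^{-h}\pmod{U^\ell}$. Thus \ref{D2} holds.

Taking all $q_j=0$, we obtain a deformation of order $\ell$. It kills every index, because $t^{n_j}+p_j=0$. Apply Proposition~\ref{prop:criterion}.
\end{proof}

\TorOrd*

\begin{proof}
The first statement combines Propositions~\ref{prop:long} and~\ref{prop:all}. For the second, recall that $r(K)\ge1$ when $K$ is non-trivial.
\end{proof}

\subsection{L-space companions}
In a staircase every arrow runs from a source to a sink. The substitution used in Proposition~\ref{prop:all} can then be made on the long arrows alone, which raises the order of the deformation.

\TorOrdL*

\begin{proof}
Mirroring both $P$ and $K$ if necessary, we may assume that $K$ is concordant to $J$. We may also assume that $n:=\Ord_i(J)$ is positive.

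By Section~\ref{subsec:bases}, $C/(WZ)=S\oplus C'$, where $S$ is the staircase \eqref{eq:staircase} of $J$. Modulo $W$ or modulo $Z$, the homology of $C'$ is torsion. We choose the bases of Section~\ref{subsec:bases} compatibly with this splitting, using the generators $x_j,y_j$ for $S$. Then each $(y_j,x_{j-1})$ is one of the pairs $(\eta_{j'},\eta_{j'}')$, with $n_{j'}=a_j$, and $\xi_0=x_0$. Moreover $\partial_0x_j=0$ for all $j$, and no $y_j$ appears in the image under $\partial_0$ of a basis element of $V$.

Define an $\bF[U,Z]$-linear map $\phi$ by
\[
\phi(y_j)=t^{a_j}x_{j-1}\qquad\text{whenever }a_j\ge n,
\]
and let $\phi$ vanish on the other elements of the horizontally simplified basis. Then $\phi^2=\phi\,\partial_0=\partial_0\phi=0$. Also $\phi$ does not lower the Alexander grading, since $A(x_{j-1})=A(y_j)+a_j$.

It follows that $d=\partial_0+\phi$, together with $\zeta=x_0Z^{-h}$ and $q_1=\dots=q_r=0$, is a deformation of order $\ell n$. It kills the index of each pair $(y_j,x_{j-1})$ with $a_j\ge n$, and there are at least $i$ such pairs. Proposition~\ref{prop:criterion} gives $\Ord_i(P(K))\ge\ell n$.
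\end{proof}

\section{Proof of the bounds on iterated satellites, and applications}\label{sec:apps}

\Iterate*

\begin{proof}
The iterated satellite is a satellite of $K$ with a single pattern, whose winding number is $\ell_k\cdots\ell_1$. Apply Theorem~\ref{thm:torsion} to that pattern, and then \eqref{eq:AE}.
\end{proof}

\ConjCases*

\begin{proof}
Case (a) follows from Theorem~\ref{thm:torsion} and \eqref{eq:AE}. Case (c) is Theorem~\ref{thm:iterate} for the patterns $P'$ and $P$.

In case (b), let $J$ be the L-space knot. If $\Ord(J)=1$, then all the exponents in its staircase equal one, and $J$ has the Alexander polynomial of some $T_{2,2g+1}$. So $\Ord(J)\ge2$, and Theorem~\ref{thm:Lspace} and \eqref{eq:AE} give the bound. For $3\le p<q$, the torus knot $T_{p,q}$ is an L-space knot whose Alexander polynomial is $1-x+x^p-\cdots$ up to a power of $x$. Hence it satisfies the hypothesis.
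\end{proof}

\Apps*

\begin{proof}
Let $n=\Ord(P(K))$, so that $n\ge|\ell|$ by Theorem~\ref{thm:torsion}.

For (a) we may assume that $n\ge1$. A horizontally simplified basis for $P(K)$ contains elements with $\partial\eta\equiv W^n\eta'\pmod Z$. Then
\[
\gr_w(\eta')-\gr_w(\eta)=2n-1\qquad\text{and}\qquad A(\eta')-A(\eta)=n,
\]
so the gradings $\delta=\gr_w-A$ of $\eta$ and $\eta'$ differ by $n-1$. A Floer thin knot has $\HFKh$ in a single $\delta$-grading, and quasi-alternating knots are thin \cite{MO}.

For (b), Juh\'asz, Miller and Zemke \cite[Corollary 1.7]{JMZ} proved that every slice disk for a knot of torsion order $n$ has at least $n+1$ local minima.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $K$ be a ribbon knot of fusion number one, such as $6_1$. Hom, Kang and Park \cite[Theorem 1.1]{HKP} showed that the cable $K_{\ell,1}$ bounds a ribbon disk with $\ell+1$ local minima. By \cite{JMZ} and Theorem~\ref{thm:torsion}, $\Ord(K_{\ell,1})=\ell$. Thus $\ell$ is exactly the least torsion order among satellites of non-trivial knots with winding number $\ell\ge1$, and Corollary~\ref{cor:apps}(b) is sharp. For these cables, Conjecture~\ref{conj:HLP} predicts that the unknotting number exceeds the fusion number. A proof of the full conjecture will therefore need a lower bound for $u$ which, unlike $\Ord$, is not also a lower bound for the fusion number.
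\end{rem}

\end{document}
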